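# Symplectic singularities of Hamiltonian reductions and a complex Kirwan theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a complex reductive group act in a Hamiltonian way on an affine variety with symplectic singularities. We prove that the normalization of every component of the Hamiltonian reduction has symplectic singularities, with no assumption on the action. This is the conjecture of Kaledin, Lehn and Sorger up to normalization, and we show that normalization cannot be omitted. We then prove that the reduced fibres of Knop's invariant moment map on the categorical quotient are always normal with symplectic singularities. In the conical case they are irreducible. This proves Losev's conjecture, the complex analogue of Kirwan's connectedness theorem. We also prove the Lagrangian conjecture of Finkelberg, Ginzburg and Travkin for hyperspherical varieties.

## 1. Introduction

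We work over $\mathbb C$. Varieties are reduced and irreducible. A *symplectic variety* [Be] is a normal variety with a symplectic form $\omega$ on its smooth locus that extends to a regular 2-form on a resolution. A *Poisson subvariety* is a closed subvariety defined by a Poisson ideal.

Let $G$ be a reductive group. A *Hamiltonian $G$-variety* is an affine symplectic variety $X$, possibly singular, with a $G$-action preserving $\omega$ and an equivariant moment map $\mu:X\to\mathfrak g^*$. Put
$$\pi:X\to Q=X/\!/G,\qquad \psi:Q\to\mathfrak c=\mathfrak g^*/\!/G,\qquad X/\!/\!/G=\mu^{-1}(0)/\!/G .$$
The map $\psi$ induced by $\mu$ is the *invariant moment map*. We call $X$ *conical* if it has a $\mathbb G_m$-action commuting with $G$, for which $\mu$ has positive degree and $\mathbb C[X]^G$ is non-negatively graded.

For a connected compact group acting on a connected compact Hamiltonian manifold, the fibres of the analogue of $\psi$ are the symplectic reductions. Kirwan [Ki] proved that they are connected. In the complex setting $X/\!/\!/G$ is only a closed subscheme of a fibre of $\psi$, and it can be reducible. We study the singularities of both spaces.

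### Previous results

**The invariant moment map.** Knop's description of collective functions [K1] rests on the geometry of this map for complex cotangent bundles. After Stein factorization, he proved that its fibres are connected and, for affine base, that preimages of prime divisors are reduced [K1, Theorems 6.1, 7.5]; see also [K2]. He called his results on the special fibres "rather incomplete". He treated symplectic representations in [K3].

Losev proved that $\psi$ is equidimensional [L1], and that so is $\psi\pi$ for smooth $X$ [L2]. Let $C_X$ be the spectrum of the integral closure of $\mathbb C[\mathfrak c]$ in $\mathbb C[Q]$. Losev conjectured the following for smooth conical $X$ [L2, §1].

> **(Irr)** Every fibre of $Q\to C_X$ is irreducible.

He proved (Irr), and normality of the fibres, assuming that $C_X$ is smooth and that $X\to C_X$ is smooth in codimension one [L2, Theorem 1.4]. This covers cotangent bundles of affine varieties and symplectic representations. For non-conical $X$, Knop found a disconnected fibre (see [L2]).

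**Hamiltonian reductions.** Kaledin, Lehn and Sorger conjectured that, for a representation $V$, the irreducible components of $T^*V/\!/\!/G$ are symplectic varieties; see [Te, Conjecture 2.1]. Symplectic singularities were known for finite groups [Be], for quiver varieties [BS], and for tori, sufficiently large representations and several further families [HSS1, HSS2]. Fu and Liu [FL] recently treated cotangent bundles of 2-large smooth affine $G$-varieties.

**Hyperspherical varieties.** Let $\mathfrak b\subset\mathfrak g$ be a Borel subalgebra. Finkelberg, Ginzburg and Travkin conjectured that $\mu^{-1}(\mathfrak b^\perp)$ is Lagrangian when $X$ is hyperspherical [FGT, Conjecture 1.1.1(a)]. This was known for polarizable $X$ and for the families checked in [FGT].

### New results

**Theorem A.** *Let $G$ be reductive and let $X$ be a Hamiltonian $G$-variety. The normalization of every Poisson subvariety of $X/\!/\!/G$ is a symplectic variety. In particular, this holds for every irreducible component.*

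In Theorems B–D the group $G$ is connected. Fix a Borel subgroup $B=TU$, with $T$ a maximal torus and $W$ its Weyl group.

We define the little Weyl group by Knop's construction. The group $W$ acts on $Q\times_{\mathfrak c}\mathfrak t^*$ with quotient $Q$, so it permutes the irreducible components transitively. Choose a component $Q'$. Let $\widetilde Q$ be its normalization and let $\mathfrak a$ be the closure of its image in $\mathfrak t^*$. Let $W_X\subset\operatorname{Aut}(\mathfrak a)$ be the image of the stabilizer of $Q'$ in $W$. Then $W_X$ acts on $Q'\subset Q\times\mathfrak a$. The map $\widetilde Q/W_X\to Q$ is finite and birational, hence an isomorphism. We obtain maps
$$\lambda:\widetilde Q\to\mathfrak a,\qquad \varphi:Q\to\mathfrak a/W_X ,$$
and $\psi$ is $\varphi$ followed by a finite map. Put $r=\dim\mathfrak a$ and $2c=\dim Q-r$.

**Theorem B.** *Let $X$ be any Hamiltonian $G$-variety.*

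1. *The set $\mathfrak a$ is an affine subspace of $\mathfrak t^*$, and $\lambda$ is flat.*
2. *Every scheme-theoretic fibre of $\lambda$ is a disjoint union of symplectic varieties.*
3. *Every fibre of $\psi$, with its reduced structure, is a disjoint union of symplectic varieties of dimension $2c$. In particular, it is normal.*

**Theorem C.** *Let $X$ be conical.*

1. *All fibres of $\lambda$ and $\varphi$ are non-empty and irreducible, and $C_X=\mathfrak a/W_X$. Thus (Irr) holds, and all fibres of $X\to C_X$ are connected.*
2. *Suppose that the smooth locus $X_{\rm reg}$ is simply connected. Then $W_X$ is generated by reflections, the maps $\varphi$ and $\varphi\pi$ are faithfully flat, and every scheme-theoretic fibre of $\varphi$ is a symplectic variety.*

For example, let $O_1,\dots,O_n$ be nilpotent orbits in a semisimple Lie algebra. Applying Theorem C to the product of the normalizations of their closures shows that
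$$\{(x_i)\in\textstyle\prod\overline{O_i} : x_1+\dots+x_n\text{ is nilpotent}\}/\!/G$$
is irreducible.

**Theorem D.** *Let $X$ be any Hamiltonian $G$-variety.*

1. *Every irreducible component of a fibre of $\varphi\pi$ has dimension $\dim X-r$ and maps onto a component of a fibre of $\varphi$.*
2. *We have $\dim\mu^{-1}(\mathfrak b^\perp)\le\frac12\dim X+c$. If $X$ is smooth and $\mathbb C[X]^G$ is Poisson commutative, then $\mu^{-1}(\mathfrak b^\perp)$ is Lagrangian. In particular, this holds for every hyperspherical variety.*

Section 9 shows that normalization is necessary in Theorem A, already for a representation of $Sp_4$. It also gives a semisimple counterexample to the second assertion of the Kaledin–Lehn–Sorger conjecture, which concerns symplectic resolutions.

### Method

Theorem A rests on the fact that poles of a differential form on a resolution of a reductive quotient can be detected upstairs. Related descent statements appear in [Br], [HJ] and, for finite maps, [Ka].

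Theorem A allows singular $X$, so we can apply it to the product of $X$ with the affine closure of $T^*(G/U)$. This is the complex form [DKS] of symplectic implosion [GJS]. It exhibits $\widetilde Q$ as the quotient of a symplectic variety by a torus, and for tori the fibres can be analysed directly.

## 2. Preliminaries

We use the standard properties of reductive quotients in characteristic zero. They are surjective, commute with base change on the quotient, and take closed embeddings to closed embeddings and finite maps to finite maps. Each fibre contains exactly one closed orbit. We also use the following published results.

**(F1)** Symplectic varieties have canonical, hence rational, singularities [Be]. A reductive quotient of an affine variety with rational singularities has rational singularities [Bo]. Such varieties are Cohen–Macaulay.

**(F2)** The normalization of a Poisson subvariety of a symplectic variety is a symplectic variety for the induced bracket [Ka, Theorem 2.5].

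**(F3)** For $G$ semisimple and simply connected, $\mathbb C[T^*(G/U)]$ is finitely generated [GR], and its spectrum is a symplectic variety [Ga].

**(F4)** Regular forms on the smooth loci of varieties with canonical singularities have a functorial pull-back along arbitrary morphisms of such varieties. It agrees with the usual pull-back on Kähler forms [Ke]. We need this only in Section 7.

### Forms without poles

Call a rational differential form on a variety $Z$ *pole-free* if its pull-back to a resolution of $Z$ is regular. This does not depend on the resolution. On a smooth variety, pole-free means regular.

**Lemma 2.1.** *Let $f:Z'\to Z$ be a morphism of varieties and let $\alpha$ be a rational form on $Z$.*

1. *Suppose that $f(Z')$ meets the open set where $Z$ is smooth and $\alpha$ is regular. If $\alpha$ is pole-free, so is $f^*\alpha$.*
2. *Suppose that $Z$ and $Z'$ are affine, that $f$ is invariant under a reductive group $H$ acting on $Z'$, and that $Z'/\!/H\to Z$ is finite and surjective. If $f^*\alpha$ is pole-free, so is $\alpha$.*

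*Proof.* Let $\widehat Z\to Z$ be a resolution that is an isomorphism over the smooth locus.

(1) The rational map $Z'\dashrightarrow\widehat Z$ becomes a morphism on some resolution of $Z'$. Pull back $\alpha$ along it.

(2) Let $E\subset\widehat Z$ be a prime divisor, and let $A\subset\widehat Z$ be an affine open set meeting $E$. Let $Z''$ be the unique component of $Z'\times_ZA$ dominating $Z'$, with its reduced structure. It is $H$-stable and birational to $Z'$. The quotient $Z''/\!/H$ is closed in $(Z'/\!/H)\times_ZA$. It is therefore finite over $A$, and it dominates $A$. Hence $Z''\to A$ is surjective.

Let $Y$ be a resolution of $Z''$. The map $g:Y\to A$ is surjective, and $g^*\alpha$ is regular by (1). By surjectivity, some prime divisor $D\subset g^{-1}(E)$ dominates $E$. Near a general point of $D$ and its image there are analytic coordinates in which
$$g(t,y,z)=(s,y)=(t^m,y),\qquad E=\{s=0\},\qquad m\ge1 .$$
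Write $\alpha=\sum a_I\,dy_I+\sum b_J\,ds\wedge dy_J$. Since $g^*\alpha$ is regular, the functions $a_I(t^m,y)$ and $t^{m-1}b_J(t^m,y)$ are regular. So no $a_I$ or $b_J$ has a pole along $s=0$. ∎

### Poisson schemes

Write $H_f=\{f,\cdot\}$. We choose signs so that $\omega(v,H_f)=df(v)$, and so that $\xi\in\mathfrak g$ acts by the Hamiltonian vector field of $\mu_\xi=\langle\mu,\xi\rangle$. Vector fields on a scheme of finite type preserve its reduced subscheme, its irreducible components and their singular loci [Se].

Say that an affine Poisson scheme of finite type is *of symplectic type* if the following holds for every Poisson subvariety $S$: the bracket on $S$ is generically non-degenerate, and the inverse 2-form $\omega_S$ is pole-free. By (F2), affine symplectic varieties are of symplectic type.

Let $S^\circ\subset S$ be the open set where $S$ is smooth and the bracket is non-degenerate. We call $S^\circ$ a *leaf*.

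**Lemma 2.2.** *Let $P$ be of symplectic type. Every Poisson subvariety $S\subset P$ has even dimension, and its normalization is a symplectic variety. Moreover, $P$ is the disjoint union of finitely many leaves.*

*Proof.* Generic non-degeneracy forces $\dim S$ to be even. Hamiltonian vector fields preserve $S\setminus S^\circ$, so the components of this set are Poisson subvarieties. They too have even dimension, hence codimension at least two.

The bracket therefore extends to the normalization of $S$. The form $\omega_S$ extends to its smooth locus and is inverse to the bracket there. Since $\omega_S$ is pole-free, the normalization is a symplectic variety.

By Noetherian induction, finitely many leaves cover $P$. A smooth symplectic variety has no proper Poisson subvarieties, so two leaves that meet are equal. ∎

Let $Z$ be a closed subvariety of an affine symplectic variety. Its generic point lies in a unique leaf $L^\circ$. We write $\omega_Z$ for the restriction of $\omega_L$ to $Z$. By Lemma 2.1(1),
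$$\omega_Z\text{ is pole-free.}\tag{2.1}$$

## 3. Proof of Theorem A

By Lemma 2.2, it suffices to prove the following.

**Theorem 3.1.** *The scheme $X/\!/\!/G$ is of symplectic type.*

*Proof.* Let $S\subset X/\!/\!/G\subset Q$ be a Poisson subvariety. Put
$$F=\pi^{-1}(S)\cap\mu^{-1}(0),\qquad F_d=\{x\in F:\dim Gx\le d\}.$$
These sets are closed and $G$-stable, and $\pi(F)=S$. Choose the least $d$ with $\pi(F_d)=S$. Choose an irreducible component $Z$ of $F_d$ with $\pi(Z)=S$, and put $Y=GZ$. Thus $Y$ is a finite union of translates of $Z$.

*Step 1: general fibres of $Y\to S$ are single orbits.* Over the dense open set $S_0=S\setminus\pi(F_{d-1})$, all orbits in $F_d$ have dimension $d$. They are therefore closed, and each fibre contains exactly one.

*Step 2: for $f\in\mathbb C[X]^G$, the field $H_f$ is tangent to $Y$.* It annihilates every $\mu_\xi$. It preserves the ideal generated by the ideal of $S$, because $S$ is Poisson. So its local holomorphic flow preserves $F$. The flow commutes with the action of $\mathfrak g$, so it preserves the dimension of orbits. Hence it preserves $F_d$ and each component of $F_d$.

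*Step 3: the form descends.* The forms $\omega_{gZ}$ define a $G$-invariant rational 2-form $\beta$ on $Y$. At a general point $y$ of any component of $Y$, we compute in the leaf of $X$ through $y$. For $v\in T_yY$, $\xi\in\mathfrak g$ and $f\in\mathbb C[X]^G$ we get
$$\beta(v,\xi y)=d\mu_\xi(v)=0,\qquad \beta(v,H_f)=df(v).\tag{3.1}$$

By Step 1, a nowhere dense closed $G$-stable subset of $Y$ has proper closed image in $S$. So we may shrink $S_0$ until it is smooth, its preimage $Y_0$ is smooth over it, and $\beta$ is regular and satisfies (3.1) on $Y_0$. The fibres of $Y_0\to S_0$ are orbits, so the first identity says that $\beta$ is a section of $\pi^*\Omega^2_{S_0}$. It is invariant and $Y_0/\!/G=S_0$. Hence $\beta=\pi^*\sigma$ for a 2-form $\sigma$ on $S_0$.

The second identity gives $\sigma(\cdot,H_f)=df$ for all $f\in\mathbb C[S]$. Thus the bracket on $S_0$ is non-degenerate and $\sigma=\omega_S$.

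*Step 4: the form is pole-free.* The pull-back of $\omega_S$ to $Z$ is $\omega_Z$, which is pole-free by (2.1). The map $Z/\!/G^\circ\to S$ is finite and surjective. By Lemma 2.1(2), $\omega_S$ is pole-free. ∎

## 4. Torus actions

**Proposition 4.1.** *Let $T$ be a torus and let $N$ be a Hamiltonian $T$-variety with moment map $\lambda$. Let $\mathfrak a\subset\mathfrak t^*$ be the affine span of $\lambda(N)$.*

1. *The map $N/\!/T\to\mathfrak a$ is flat, and its scheme-theoretic fibres are disjoint unions of symplectic varieties.*
2. *For general $a\in\mathfrak a$, all $T$-orbits in $\lambda^{-1}(a)$ have dimension $\dim\mathfrak a$.*

*Proof.* The function $\lambda_\xi$ is constant exactly when $\xi$ acts trivially. So $\mathfrak a$ is a translate of $\mathfrak t_0^\perp$, where $T_0$ is the kernel of the action. After translating $\lambda$ and dividing by $T_0$, we may assume that the action is faithful and $\mathfrak a=\mathfrak t^*$. Put $n=\dim N$ and $r=\dim T$.

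The leaves of $N$ are $T$-stable. Partition each leaf according to the identity component $T'$ of the stabilizer, and take connected components. This gives finitely many $T$-stable strata $\Sigma$. Each is open in the $T'$-fixed locus of a leaf, so it is smooth and symplectic. Put $k=\dim T'$. The map $\lambda|_\Sigma$ is a moment map, so it has constant rank $r-k$, and $\lambda_\xi$ is constant on $\Sigma$ for $\xi\in\mathfrak t'$. Consequently
$$\dim(\Sigma\cap\lambda^{-1}(a))\le\dim\Sigma-r+k.\tag{4.1}$$

Let $\Sigma_0$ be the open stratum. A faithful torus action is generically free, so $k=0$ on $\Sigma_0$ and $\lambda$ is smooth there. We claim that every other stratum satisfies
$$\dim\Sigma\le n-k-1.\tag{4.2}$$
If $k=0$, then $\Sigma$ lies in a non-open leaf, and (4.2) is clear. Suppose $k>0$. The points of $\Sigma$ are fixed by $T'$, so $\Sigma$ maps injectively to $N/\!/T'$. This variety has dimension at most $n-k$. For $0\ne\xi\in\mathfrak t'$, the function $\lambda_\xi$ is non-constant on $N/\!/T'$ and constant on $\Sigma$. This proves (4.2).

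By (4.1) and (4.2), the set $\lambda^{-1}(a)\setminus\Sigma_0$ has dimension less than $n-r$. Every component of $\lambda^{-1}(a)$ has dimension at least $n-r$, so it meets $\Sigma_0$. Thus all fibres have pure dimension $n-r$ and are generically smooth as schemes. Since $N$ is Cohen–Macaulay, $\lambda$ is flat and its fibres are Cohen–Macaulay. They are therefore reduced.

The ring $\mathbb C[N]^T$ is a direct summand of $\mathbb C[N]$ as a $\mathbb C[\mathfrak a]$-module, so $N/\!/T\to\mathfrak a$ is flat. Its fibre $\lambda^{-1}(a)/\!/T$ is reduced and equidimensional. It is Cohen–Macaulay because $N/\!/T$ is, by (F1).

This fibre is the Hamiltonian reduction for the moment map $\lambda-a$. By Theorem 3.1 it is of symplectic type. Its components and the components of its singular locus are Poisson subvarieties, so they all have even dimension. The singular locus thus has codimension at least two. The fibre is normal by Serre's criterion, and Lemma 2.2 completes the proof of (1).

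Each stratum with $k>0$ maps into a proper affine subspace of $\mathfrak a$. This proves (2). ∎

## 5. Abelianization and the proof of Theorem B

From now on $G$ is connected. Passing to a finite cover changes none of our statements. We therefore assume that $G$ is the product of a torus and a simply connected semisimple group.

By (F3), $\mathcal I=\operatorname{Spec}\mathbb C[T^*(G/U)]$ is a symplectic variety. It carries an action of $G\times T$. On $T^*(G/U)=G\times^U\mathfrak u^\perp$ put
$$\mu_{\mathcal I}[g,x]=gx,\qquad\lambda[g,x]=x|_{\mathfrak t}.$$
We choose the signs of the form and of the $T$-action so that the moment map is $(-\mu_{\mathcal I},\lambda)$.

The Grothendieck–Springer map $G\times^B\mathfrak u^\perp\to\mathfrak g^*\times_{\mathfrak c}\mathfrak t^*$ is proper and birational, and its target is normal. Hence
$$\mathbb C[\mathcal I]^T=\mathbb C[\mathfrak g^*]\otimes_{\mathbb C[\mathfrak c]}\mathbb C[\mathfrak t^*].\tag{5.1}$$

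**Theorem 5.1.** *There are a Hamiltonian $T$-variety $N$ and an isomorphism $N/\!/T\cong\widetilde Q$ under which the moment map of $N$ induces $\lambda:\widetilde Q\to\mathfrak a\subset\mathfrak t^*$.*

*Proof.* Consider
$$P=(X\times\mathcal I)/\!/\!/G=(X\times_{\mathfrak g^*}\mathcal I)/\!/G .$$
The torus $T$ acts on $P$ with moment map $\lambda$. Taking $T$-invariants first and using (5.1), we get an isomorphism of schemes
$$P/\!/T=(X\times_{\mathfrak c}\mathfrak t^*)/\!/G=Q\times_{\mathfrak c}\mathfrak t^*.\tag{5.2}$$
The induced bracket extends that of $\mathbb C[Q]$, and $\mathbb C[\mathfrak t^*]$ is central.

The components of $P$ are $T$-stable. Their images are closed and irreducible, and they cover $P/\!/T$. So some component $N'$ satisfies $N'/\!/T=Q'$. Let $N$ be its normalization. By Theorem A, $N$ is a symplectic variety. The action and the moment map lift, so $N$ is a Hamiltonian $T$-variety.

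The variety $N/\!/T$ is normal, and it maps finitely onto $Q'$. It remains to show that this map is birational. By Proposition 4.1(2), all orbits in a general fibre of $\lambda$ on $N$ have the same dimension. The same holds on $N'$, because $N\to N'$ is finite, surjective and equivariant. These orbits are therefore closed. So the general fibres of $N\to N/\!/T$ and of $N'\to Q'$ are single orbits. Both quotients then have function field $\mathbb C(N)^T=\mathbb C(N')^T$. ∎

*Proof of Theorem B.* Apply Proposition 4.1 to $N$. By flatness, $\lambda(N)$ is dense in its affine span, so this span is $\mathfrak a$. This gives (1) and (2).

For $a\in\mathfrak a$, let $\widetilde Q_a$ be the fibre of $\lambda$, and let $W_{X,a}$ be the stabilizer of $a$. Since $Q=\widetilde Q/W_X$, the reduced fibre of $\varphi$ over the class of $a$ is
$$\Big(\bigsqcup_{b\in W_Xa}\widetilde Q_b\Big)\Big/W_X=\widetilde Q_a/W_{X,a}.\tag{5.3}$$
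It is normal of pure dimension $2c$. A reduced fibre of $\psi$ is a finite disjoint union of such schemes.

By (5.2), the fibre of $\psi$ over the image of $a$ is the Hamiltonian reduction of $X\times\mathcal I$ by $G\times T$ for the moment map $(\mu-\mu_{\mathcal I},\lambda-a)$. By Theorem 3.1 it is of symplectic type. Together with normality and Lemma 2.2, this proves (3). ∎

For a coadjoint orbit $O$, the reduction $\mu^{-1}(\overline O)/\!/G$ is a closed Poisson subscheme of a fibre of $\psi$. So the conclusion of Theorem A also holds for it.

## 6. Proof of Theorem C(1)

Let $X$ be conical. Let $\mathbb G_m$ act on $\mathfrak t^*$ with weight equal to the degree of $\mu$. The resulting action on $Q\times_{\mathfrak c}\mathfrak t^*$ preserves $Q'$ and lifts to $\widetilde Q$. So $\mathfrak a$ is a linear subspace.

The ring $R=\mathbb C[\widetilde Q]$ is a graded domain. It is integral over a non-negatively graded ring, so it is non-negatively graded. Write $\mathfrak m_a\subset\mathbb C[\mathfrak a]$ for the maximal ideal of $a$.

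The degree zero part of $R/\mathfrak m_0R$ is the domain $R_0$. Idempotents of $R/\mathfrak m_0R$ are $\mathbb G_m$-invariant, so they lie in $R_0$. Hence $\widetilde Q_0$ is non-empty and connected. It is normal by Theorem B, so $R/\mathfrak m_0R$ is a domain.

The graded $\mathbb C[\mathfrak a]$-module $R$ is flat and bounded below. By the graded Nakayama lemma it has a homogeneous basis $(e_i)$. Filter $R/\mathfrak m_aR$ by the images of the spaces $R_{\le n}$. The $n$-th step has as a basis the images of those $e_i$ of degree at most $n$. Therefore the natural ring homomorphism
$$R/\mathfrak m_0R\longrightarrow\operatorname{gr}(R/\mathfrak m_aR)$$
is an isomorphism. It follows that $R/\mathfrak m_aR$ is a non-zero domain for every $a$. By (5.3), the fibres of $\varphi$ are also non-empty and irreducible.

The map $\varphi$ factors as a dominant map $Q\to C_X$ followed by a finite map $C_X\to\mathfrak a/W_X$. Each fibre of $\varphi$ is irreducible, so it maps to one point of $C_X$. The finite map thus has degree one, and it is an isomorphism because its target is normal.

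Finally, the connected components of a fibre of $\varphi\pi$ are closed and $G$-stable. They have disjoint closed images covering a fibre of $\varphi$, so there is only one. ∎

(Irr) follows for disconnected $G$ as well. Indeed, $Q$ and $C_X$ are then the quotients by $G/G^\circ$ of the corresponding varieties for $G^\circ$. Each fibre for $G$ is the image of a fibre for $G^\circ$.

## 7. Isotropy and the proof of Theorem D

We show that the fibres of $(\mu,\pi):X\to\mathfrak g^*\times Q$ are isotropic. The first lemma adapts the familiar Hilbert–Mumford argument for null cones to singular varieties.

**Lemma 7.1.** *If $Z$ is a closed subvariety of $\mu^{-1}(0)\cap\pi^{-1}(q)$, then $\omega_Z=0$.*

*Proof.* Let $L^\circ$ be the leaf containing the generic point of $Z$. The normalization of $L$ is a Hamiltonian $G$-variety whose quotient is finite over $Q$. Replacing $X$ by it, and $Z$ by its strict transform, we may assume that $Z$ meets $X_{\rm reg}$.

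We may also replace $Z$ by $\overline{GZ}$. Indeed, suppose that $\omega$ vanishes generically on $\overline{GZ}$. Then its pull-back to $G\times(Z_{\rm reg}\cap X_{\rm reg})$ vanishes, and restricting to $1\in G$ gives $\omega_Z=0$.

Let $\theta$ be the left-invariant Maurer–Cartan form of $G$. The moment map equations give
$$\mathrm{act}^*\omega=\mathrm{pr}_X^*\,\omega\pm d\langle\mu,\theta\rangle\quad\text{on }G\times X.\tag{7.1}$$
Let $Gx$ be the unique closed orbit in $Z$. Using (F4), pull (7.1) back to $G\times\{x\}$. The right side vanishes because $\mu(x)=0$. Hence the pull-back of $\omega$ to $Gx$ is zero.

For a cocharacter $\gamma$ of $T$, let $Z_\gamma$ be the closed set of $z\in Z$ for which $\lim_{t\to0}\gamma(t)z$ exists and lies in $Gx$. By the Hilbert–Mumford criterion [Bi], the countably many sets $GZ_\gamma$ cover $Z$. So for some $\gamma$ there is a smooth locally closed subvariety $Y\subset Z_\gamma\cap X_{\rm reg}$ with $GY$ dense in $Z$.

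The map $h_t(y)=\gamma(t)y$ extends to a morphism $h:\mathbb A^1\times Y\to X$. By (F4), $h^*\omega$ is regular, and its restriction to $\{t\}\times Y$ is $h_t^*\omega$. For $t\ne0$ this equals $\omega|_Y$, so the same holds for $t=0$. Since $h_0$ factors through $Gx$, we get $\omega|_Y=0$.

Now (7.1) shows that the pull-back of $\omega$ to $G\times Y$ vanishes. As $GY$ is dense in $Z$, we conclude that $\omega_Z=0$. ∎

**Proposition 7.2.** *Let $y\in\mathfrak g^*$ and $q\in Q$. Put $O=Gy$, and let $2\ell$ be the rank of the bracket of $Q$ at $q$. Every closed subvariety $Z\subset\mu^{-1}(y)\cap\pi^{-1}(q)$ satisfies $\omega_Z=0$ and*
$$\dim Z\le\tfrac12(\dim X-\dim O)-\ell .$$

*Proof.* By (5.1), $\overline O$ is a Poisson subvariety of a torus reduction of $\mathcal I$. Theorem A thus recovers the known fact that its normalization $\widetilde O$ is a symplectic variety. Choose the sign of its form so that the moment map is minus the natural map to $\mathfrak g^*$.

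The zero fibre of the moment map of $X\times\widetilde O$ is finite over $X$, so its quotient is finite over $Q$. The irreducible set $Z\times\{y\}$ therefore lies in a single fibre of the quotient map. Lemma 7.1 gives $\omega_Z=0$.

Let $z\in Z$ be general, and let $L^\circ$ be its leaf. In $T_zL^\circ$ consider
$$E_1=\mathfrak gz,\qquad E_2=\{H_f(z):f\in\mathbb C[X]^G\}.$$
The subspaces $E_1$, $E_2$ and $T_zZ$ are mutually orthogonal. The form has rank $\dim O$ on $E_1$ and rank $2\ell$ on $E_2$. So $T_zZ$ is an isotropic subspace orthogonal to a symplectic subspace of dimension $\dim O+2\ell$. The bound follows because $\dim L^\circ\le\dim X$. ∎

*Proof of Theorem D.* Let $C$ be a closed subvariety of a fibre of $\psi\pi$. Each fibre of $\mathfrak g^*\to\mathfrak c$ is a finite union of orbits, so the generic point of $C$ maps into some orbit $O$. By Theorem B(3), it also maps into a leaf of a fibre of $\psi$. Let $2\ell$ be the dimension of this leaf, so that $\dim\overline{\pi(C)}\le2\ell\le2c$. Proposition 7.2 gives
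$$\dim C\le\dim\overline{\mu(C)}+\tfrac12(\dim X-\dim O)+\tfrac12\dim\overline{\pi(C)}.\tag{7.2}$$

(1) Let $m$ be the maximal dimension of a coadjoint orbit in $\mu(X)$. For general $x\in X$, the rank of $d\mu$ equals $\dim Gx$. The image of $X$ in $\mathfrak c$ has dimension $r$, so
$$\dim Gx=\dim\overline{\mu(X)}\ge m+r .$$
Hence $\dim X\ge\dim Q+\dim Gx\ge m+2r+2c$.

Let $C$ be a component of a fibre of $\varphi\pi$. It is $G$-stable, so $\pi(C)$ is closed. Its dimension is at least $\dim X-r$. By (7.2),
$$\dim X-r\le\dim C\le\tfrac12\big(\dim X+m+\dim\pi(C)\big)\le\dim X-r-c+\tfrac12\dim\pi(C).$$
Since $\dim\pi(C)\le2c$, equality holds throughout. So $\dim C=\dim X-r$ and $\dim\pi(C)=2c$.

(2) Let $C$ be a component of $\mu^{-1}(\mathfrak b^\perp)$. It lies over $0\in\mathfrak c$. By [CG, Theorem 3.3.7], $\dim(O\cap\mathfrak b^\perp)\le\frac12\dim O$. So (7.2) gives $\dim C\le\frac12\dim X+c$.

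If $\mathbb C[X]^G$ is Poisson commutative, then $c=0$ by Theorem B(3). If $X$ is smooth, then $C$ is coisotropic, being a component of the zero fibre of the moment map of a solvable group [CG, Theorem 1.5.7]. Under both assumptions $C$ is Lagrangian. Hyperspherical varieties are by definition smooth and affine, with Poisson commutative field of invariants. ∎

## 8. The little Weyl group: proof of Theorem C(2)

Let $\mathcal R$ be the set of non-trivial elements of $W_X$ that fix a prime divisor of $\widetilde Q$ pointwise. It generates a normal subgroup $W'\subset W_X$. Since $\lambda$ is flat, each $s\in\mathcal R$ fixes a hyperplane of $\mathfrak a$. The direction space of $\mathfrak a$ is rational, by the proof of Proposition 4.1, so $s$ is a reflection of order two.

**Proposition 8.1.** *For every Hamiltonian $G$-variety $X$, the group $W_X/W'$ is a quotient of $\pi_1(X_{\rm reg})$.*

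*Proof.* Let $\Delta\subset Q$ be the image of the set of points of $\widetilde Q$ whose stabilizer is not contained in $W'$. It is closed of codimension at least two, and it does not dominate $\mathfrak a/W_X$. The map $\widetilde Q/W'\to Q$ is étale outside $\Delta$.

Suppose that $\pi^{-1}(\Delta)$ contains a prime divisor $D$. By Theorem D(1), the image of $D$ in $\mathfrak a/W_X$ has dimension $r-1$. A general fibre of $D$ over this image then contains a component of a fibre of $\varphi\pi$. That component has image of dimension $2c$ in $Q$. Hence $\dim\Delta\ge r-1+2c=\dim Q-1$, a contradiction.

The field $\mathbb C(Q)$ is algebraically closed in $\mathbb C(X)$. Indeed, an element of $\mathbb C(X)$ integral over $\mathbb C[Q]$ is regular because $X$ is normal, and invariant because $G$ is connected. Therefore
$$\mathbb C(X)\otimes_{\mathbb C(Q)}\mathbb C(\widetilde Q/W')$$
is a field, Galois over $\mathbb C(X)$ with group $W_X/W'$. The normalization of $X$ in this field is étale outside $\pi^{-1}(\Delta)$, which has codimension at least two. By purity of the branch locus it is étale over $X_{\rm reg}$. ∎

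*Proof of Theorem C(2).* By Proposition 8.1 we have $W_X=W'$. So $W_X$ is a reflection group and $\mathfrak a/W_X$ is an affine space.

Let $s\in\mathcal R$, with fixed hyperplane $\mathfrak a^s$. The scheme $\lambda^{-1}(\mathfrak a^s)$ is flat over $\mathfrak a^s$ with irreducible fibres, so it is irreducible. It is therefore the divisor fixed by $s$, and it contains $\widetilde Q_0$. Since $\widetilde Q_0$ is reduced, $W_X$ acts trivially on $R/\mathfrak m_0R$, where $R=\mathbb C[\widetilde Q]$.

By averaging, we may choose the basis $(e_i)$ of Section 6 to be $W_X$-invariant. It is then also a basis of $\mathbb C[Q]=R^{W_X}$ over $\mathbb C[\mathfrak a]^{W_X}$. Hence $\varphi$ is faithfully flat and
$$\widetilde Q=Q\times_{\mathfrak a/W_X}\mathfrak a .$$
The scheme-theoretic fibres of $\varphi$ are thus those of $\lambda$, which are symplectic varieties.

Finally, $X$ is Cohen–Macaulay and $\varphi\pi$ is surjective and equidimensional over a smooth base. So $\varphi\pi$ is faithfully flat. ∎

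## 9. Two counterexamples

In this section reductions carry their reduced structure, as in [Te].

Let $F$ be a vector space with a non-degenerate quadratic form. The moment map of $SL_2$ on $\mathbb C^2\otimes F$ sends $(f_1,f_2)$ to its Gram matrix. The quotient map is $(f_1,f_2)\mapsto f_1\wedge f_2\in\Lambda^2F$.

**Proposition 9.1.** *Let $G=Sp(E)$ with $\dim E=4$. Let $M$ be its five-dimensional irreducible representation, and let $V=M\oplus E\oplus E$. Then $T^*V/\!/\!/G$ has a non-normal irreducible component.*

*Proof.* The representation $M$ is orthogonal and $\mathfrak g=\Lambda^2M$. We have $T^*V=M\oplus M\oplus(E\otimes F)$ with $\dim F=4$. The moment map is
$$\mu(u,v,w)=u\wedge v+\mu'(w),$$
where $\mu'$ is the moment map of $E\otimes F$.

Fix a non-isotropic $b\in M$. The stabilizer of the line $\mathbb Cb$ is
$$K=(SL(E_1)\times SL(E_2))\rtimes\langle\tau\rangle .$$
Here $E=E_1\oplus E_2$, and the involution $\tau$ exchanges the two planes and sends $b$ to $-b$. The set of non-isotropic vectors is $G\times^K\mathbb C^\times b$.

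Write $u=sb$ and $v=pb+v'$, with $s\neq0$ and $v'\perp b$. We have $\mathfrak g=\mathfrak k\oplus(b\wedge b^\perp)$. So the equation $\mu=0$ determines $v'$ and requires the $\mathfrak k$-component of $\mu'(w)$ to vanish. The open subset $(u,u)\ne0$ of the reduction is therefore
$$(\mathbb C^\times\times\mathbb C\times Y\times Y)/\langle\tau\rangle,\qquad \tau(s,p,y_1,y_2)=(-s,-p,y_2,y_1),$$
where $Y=(\mathbb C^2\otimes F)/\!/\!/SL_2$. The two families of isotropic planes in $F$ give two components $Y_+$ and $Y_-$ of $Y$, which meet at $0$.

The image of $\mathbb C^\times\times\mathbb C\times Y_+\times Y_-$ is an irreducible component of the quotient by $\tau$. The map onto it is finite. It is birational because $\tau$ moves this product to a different component. It is not injective, since $(s,p,0,0)$ and $(-s,-p,0,0)$ have the same image. So this component is not normal. ∎

The second assertion of [Te, Conjecture 2.1] says that $V/\!/G$ is smooth if every component of $T^*V/\!/\!/G$ has a symplectic resolution.

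**Proposition 9.2.** *Let $G=SL_3\times SL_2$ and $V=(\mathbb C^3\otimes\mathbb C^2)\oplus(\mathbb C^2)^{\oplus4}$. Then $T^*V/\!/\!/G$ is a symplectic variety with a symplectic resolution, but $V/\!/G$ is singular.*

*Proof.* The group $SL_3$ has no non-constant invariants on $\mathbb C^3\otimes\mathbb C^2$. So $V/\!/G$ is the cone over $\mathrm{Gr}(2,4)$, which is singular.

A point of $T^*V$ is a triple $(A,A',w)$ with $A:\mathbb C^2\to\mathbb C^3$, $A':\mathbb C^3\to\mathbb C^2$ and $w\in\mathbb C^2\otimes F$, where $\dim F=8$. The $SL_3$-equation says that $AA'$ is scalar. Its rank is at most two, so $AA'=0$. The $SL_3$-invariants of $(A,A')$ are generated by the entries of $A'A$. Subject to $AA'=0$, this matrix runs through exactly the nilpotent $2\times2$ matrices. The $SL_2$-equation identifies $A'A$, up to sign, with the value of the moment map at $w$.

The reduction is therefore the reduced zero fibre of $\psi$ for $SL_2$ acting on $\mathbb C^2\otimes F$:
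$$\{f_1\wedge f_2:\text{the Gram matrix of }f_1,f_2\text{ is singular}\}\subset\Lambda^2F=\mathfrak{so}_8 .$$
It is a symplectic variety by Theorems B and C.

Let $\mathcal P\subset\mathbb P(F)$ be the quadric of isotropic lines. Then
$$T^*\mathcal P=\{(l,\,f_1\wedge f_2):l\in\mathcal P,\ f_1\in l,\ f_2\in l^\perp\}.$$
Its moment map to $\mathfrak{so}_8$ is proper and Poisson, with image the variety above. It is birational onto its image, because a general degenerate plane has a one-dimensional radical, which must be $l$. So it is a symplectic resolution. ∎

In this example $\operatorname{tr}(A'A)$ is a non-zero nilpotent function on the scheme-theoretic reduction. The example therefore does not decide [FL, Conjecture 1.5] if that statement is read as requiring the scheme to be reduced.
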